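# Quasi-isometric rigidity of filiform groups and of nilpotent Lie groups of dimension at most six

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gotfredsen and Kyed proved that quasi-isometric simply connected nilpotent Lie groups have isomorphic real cohomology algebras. We prove that the groups themselves are isomorphic if one of them has dimension at most six, is filiform, has a connected abelian subgroup of codimension one, or is metabelian with only scalar graded automorphisms. The proof is a large-scale regularity theory for quasi-isometries.

## 1. Introduction

Throughout, $G$ and $H$ are connected, simply connected, nilpotent real Lie groups, with Lie algebras $\mathfrak g$ and $\mathfrak h$. We write $\gamma_k$ for the lower central series. The associated Carnot algebra is $\operatorname{gr}\mathfrak h=\bigoplus V_k$, where $V_k=\gamma_k/\gamma_{k+1}$.

It is conjectured that quasi-isometric $G$ and $H$ are isomorphic [Co].

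**Previous results.**

- Pansu [P1, P2] proved that $\operatorname{gr}\mathfrak g\cong\operatorname{gr}\mathfrak h$. This settles nilpotency class at most 2.
- Gotfredsen and Kyed [GK, Corollary C], extending Shalom [Sh] and Sauer [Sa], proved that $H^*(G,\mathbb R)\cong H^*(H,\mathbb R)$ as graded algebras. Refinements are due to Antonelli–Young [AY] and Mukherjee–Samanta–Thandar [MST]. Amann [Am] found groups determined by these two invariants.
- Dehn functions separate further pairs [LPT, GLP].

To my knowledge the conjecture was open already in dimension 5. The two filiform groups $L_{5,6}$ and $L_{5,7}$ have the same Carnot algebra and the same cohomology algebra [Co].

The preprint [Da] announces the conjecture for finitely generated groups, by claiming that integrable measure equivalence determines the Mal'cev completion. That claim contradicts [DLT], where nilpotent groups with the same Carnot algebra are shown to be integrably measure equivalent. We do not use it.

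**New results.** Recall that $H$ is *filiform* if its class is $\dim H-1$.

**Theorem 1.** *Let $G$ be quasi-isometric to $H$. Then $G\cong H$ in each of the following cases.*

- *(a) $\dim H\le 6$.*
- *(b) $H$ is filiform, of any dimension.*
- *(c) $\mathfrak h$ has an abelian ideal of codimension one.*
- *(d) $H$ is metabelian (for instance of class 3), and every graded automorphism of $\operatorname{gr}\mathfrak h$ is scalar on $V_1$.*

In these cases the cohomology isomorphism of [GK] is thus upgraded to an isomorphism of groups. The theorem also holds for uniform measure equivalence, which coincides with quasi-isometry for these groups (see [GK, §2.2]).

Part (b) covers the one-parameter family $123457I$. Its Carnot algebra is constant, and [GK, §5] shows that its cohomology algebra is generically constant too.

Part (d) comes from a criterion valid in every class. A *chain starting in layer $k$* consists of a nonzero linear map $\chi:V_1\to\mathbb C$ and vectors $v_l\in V_l\otimes\mathbb C$ for $l\ge k$, such that $v_k\ne0$ and
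$$[X,v_l]=\chi(X)v_{l+1}\qquad(X\in V_1,\ l\ge k).$$

**Theorem 2.** *Suppose that every bi-Lipschitz self-homeomorphism of the Carnot group $\operatorname{gr}H$ is affine, that is, a translate of a graded automorphism. Suppose also that, for some $k\ge1$, the ideal $\gamma_{k+1}\mathfrak h$ is abelian and no chain starts in layers $1,\dots,k$. Then every $G$ quasi-isometric to $H$ is isomorphic to $H$.*

We do not prove the conjecture in general.

**Method.** We show that, modulo an abelian ideal, a quasi-isometry differs from a homomorphism by a subpolynomial error. The remaining lifting problem is linear, and averaging solves it.

Several ideas are borrowed. The averaging is in the spirit of [Sh, AY], and the compactness argument in §6 follows the method of Avellaneda–Lin [AL]. Lemma 3.2 is a version of the finite-type criterion of Tanaka theory [Ta, OW]. Step 1 in §5 is close to Xie's analysis of model filiform groups [Xi].

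## 2. Preliminaries

Lie algebra elements act as left-invariant vector fields, in the sense of distributions where needed. We write $|g|$ for the distance to $1$ in a left-invariant Riemannian metric. We identify $V_k$ with a complement of $\gamma_{k+1}$ in $\gamma_k$. We use the following standard facts.

**(F1)** [Gu] If $\xi=\sum\xi_k$ with $\xi_k\in V_k$, then $1+|e^\xi|\asymp1+\max_k|\xi_k|^{1/k}$.

**(F2)** [P1, P2, Br] Let $f:G\to H$ be a quasi-isometry, let $g_n\in G$, and let $r_n\to\infty$. Rescaled by $1/r_n$, the maps $f(g_n)^{-1}f(g_n\,\cdot)$ subconverge to a bi-Lipschitz homeomorphism $\operatorname{gr}G\to\operatorname{gr}H$, called a *blow-down*. It is Pansu differentiable almost everywhere. Its differentials lie in a compact set of graded isomorphisms depending only on $f$. In particular $\dim G=\dim H$.

**(F3)** We always assume that a quasi-isometry $f$ is smooth, with $\omega_f=f^{-1}df$ bounded. To arrange this, take $f$ Borel and fix a bump function $\varphi$. Replace $f(g)$ by the unique $h$ with $\int\log(h^{-1}f(gx))\varphi(x)\,dx=0$. This equation is solved layer by layer, and $f$ moves a bounded distance.

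**(F4)** The letter $S$ denotes a free nilpotent Lie group of class $s$, at least that of $G$ and $H$. Its generators $E_j$ have positive integer weights $w_j$, equal to 1 unless stated otherwise. The weights define dilations $\delta_r$, a grading of the enveloping algebra $U$, and a homogeneous quasi-norm $\|x\|$. When all weights are 1 we take the Carnot–Carathéodory norm. Every $x$ with $\|x\|\le r$ is a product of boundedly many elements $e^{tE_j}$ with $|t|\le Cr^{w_j}$.

**(F5)** Let $W$ lie in a nilpotent Lie algebra and $P$ in its enveloping algebra. Given $k$, for large $N$ we have $W^NP=QW^k$ for some $Q$. This holds because $\operatorname{ad}W$ is locally nilpotent.

**Lemma 2.1.** *Let $v$ be a function on $G$ such that $\nu(g)=\sup_x|v(xg)-v(x)|$ tends to $0$ as $g\to1$.*

- *(a) If $W^Nv=0$, then $Wv$ is constant. The constant is zero if $W\in\gamma_2$.*
- *(b) (Mautner phenomenon.) The set $\{W:Wv=0\}$ is an ideal.*

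*Proof.* (a) The function $v$ is coarsely Lipschitz and polynomial on each line $ge^{tW}$, so it is affine there. By (F1), $d(ge^{tW},g'e^{tW})=o(t)$, so all slopes agree. If $W\in\gamma_2$, then $|e^{tW}|=o(t)$, so the slope is zero.

(b) The function $\nu$ is continuous and subadditive. Its zero set is a closed subgroup. Let $K$ be the identity component, and suppose $K$ is not normal. Choose $g_n\to1$ outside its normalizer.

The $K$-orbit of $g_nK$ in $G/K$ contains a nonconstant polynomial curve through $g_nK$, and $\nu=\nu(g_n)$ on it. For large $n$ this curve crosses any given small sphere around the base point. So every such sphere contains a zero of $\nu$. But the zero set is discrete in $G/K$. ∎

**Lemma 2.2.** *Let $0<\kappa<1$ and $\kappa<\kappa'$. Suppose that $0\le\rho(T)\le CT$ for all $T>0$, that $\rho(T)=O(T^{\kappa'})$ at infinity, and that $\rho(T)/T^\kappa$ is unbounded. Then there are $T_n\to\infty$ with $\rho(T_n)\ge T_n^\kappa$ and*
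$$\rho(tT_n)\le2\max(t^\kappa,t^{\kappa'})\rho(T_n)\qquad(t>0).$$

*Proof.* The suprema of $\rho(T)/(T^\kappa+T^{\kappa'}/n)$ are finite and tend to infinity with $n$. Choose $T_n$ attaining at least half the supremum. ∎

## 3. Linear estimates

A function $v$ is *slow* if $|v(g)|\le C_\varepsilon(1+|g|)^\varepsilon$ for all $\varepsilon>0$. For quantities depending on a base point $g$ and a scale $r\ge1$, write $A\preceq B$ if $|A|\le C_\varepsilon(r+|g|)^\varepsilon B$ for all $\varepsilon>0$.

For a smooth function $v$ on $S$ and a test function $\varphi$, put
$$\langle v\rangle_{g,r}=\int_S v(g\,\delta_rx)\varphi(x)\,dx .$$
Estimates for these averages are always uniform over bounded subsets of $C_c^\infty(S)$. Define two classes of functions:

- $v\in\mathcal O^\kappa$ if $\langle v\rangle_{g,r}\preceq r^\kappa$.
- $v\in\mathcal Z^\kappa$ if $Pv\in\mathcal O^{\kappa-\deg P}$ for all homogeneous $P\in U$ of sufficiently large degree.

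Slow functions lie in $\mathcal O^0$. Integration by parts gives $E_j\mathcal O^\kappa\subset\mathcal O^{\kappa-w_j}$, so $\mathcal O^\kappa\subset\mathcal Z^\kappa$. Also, $v\in\mathcal Z^\kappa$ if and only if $E_jv\in\mathcal Z^{\kappa-w_j}$ for all $j$.

**Lemma 3.1.**

- *(a) There are a constant $C$ and a bounded set of test functions with the following property. Suppose $|E_jv(g')|\le M$ and $t^{w_j}|\langle E_jv\rangle_{g',t}|\le M$ whenever $\|g^{-1}g'\|\le Cr$ and $1\le t\le r$. Then $|v(gx)-v(g)|\le CM\log 2r$ for $\|x\|\le r$.*
- *(b) If $v\in\mathcal O^0\cap\mathcal Z^\kappa$ with $\kappa<0$, then $v-c\in\mathcal O^\kappa$ for some constant $c$.*
- *(c) If $v\in\mathcal Z^0$ and all $E_jv$ are slow, then $v-\ell$ is slow for some homomorphism $\ell:S\to\mathbb R$.*

*Proof.* A test function of integral zero can be written as $\sum E_j\varphi_j$, with $\varphi_j$ depending boundedly on it. Indeed, it is a divergence, hence a sum of left-invariant derivatives of test functions, and $\mathfrak s\subset\sum E_jU$.

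Consider two averages of $v$ against test functions of integral one, at scales comparable to $t$ and at base points $O(t)$ apart. By the above, they differ by a bounded sum of terms $t^{w_j}\langle E_jv\rangle_{g',t}$.

(a) Telescope over dyadic scales from $1$ to $r$, at both $g$ and $gx$. At scale 1, use (F4) to compare the average with the value.

(b) Suppose first that $E_jv\in\mathcal O^{\kappa-w_j}$ for all $j$, with $\kappa<0$. The dyadic telescoping series from $r$ to infinity converges, with sum $\preceq r^\kappa$. The limiting average $c$ is independent of the base point and of the normalized test function. Hence $v-c\in\mathcal O^\kappa$.

In general, apply this to $Pv$ by descending induction on $\deg P$. For $\deg P>0$ the constant vanishes, because $Pv\in\mathcal O^{-\deg P}$.

(c) By (b), $E_jv-c_j\in\mathcal O^{-w_j}$. Define $\ell$ by $\ell(E_j)=c_j$ and apply (a) to $v-\ell$. ∎

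A *homogeneous system* is a finite matrix $D=(D_{\mu k})$ over $U$, with integer orders $o_k$ for the unknowns and $e_\mu$ for the equations, such that $D_{\mu k}$ is homogeneous of degree $o_k-e_\mu$. It has *finite type* if the complex matrix $\chi(D)$ is injective for every nonzero character $\chi:\mathfrak s\to\mathbb C$.

**Lemma 3.2.** *Let $D$ have finite type. For every $k$ and every homogeneous $P$ of sufficiently large degree there is an identity*
$$P\xi_k=\sum_\mu Q_\mu(D\xi)_\mu,$$
*where $Q_\mu\in U$ is homogeneous of degree $\deg P-o_k+e_\mu$. Consequently:*

- *(a) Distributional solutions of $D\xi=0$ are polynomials.*
- *(b) If $(D\xi)_\mu\in\mathcal Z^{\kappa+e_\mu}$ for all $\mu$, then $\xi_k\in\mathcal Z^{\kappa+o_k}$.*
- *(c) If a family $\xi^g$ satisfies $\langle(D\xi^g)_\mu\rangle_{1,r}\preceq r^{e_\mu}$ for all $\mu$, then $\langle P\xi^g_k\rangle_{1,r}\preceq r^{o_k-\deg P}$ for such $P$.*

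*Proof.* Let $M$ be the graded left $U$-module with generators $\xi_k$ and relations $D\xi=0$. It suffices to show that $\dim M<\infty$.

The quotient $M/[\mathfrak s,\mathfrak s]M$ is a finitely generated module over a polynomial ring. Its fibre at every nonzero complex point vanishes. By the Nullstellensatz it is finite-dimensional.

Descend from $[\mathfrak s,\mathfrak s]$ to $0$ through graded ideals $\mathfrak i'=\mathfrak i\oplus\mathbb RZ$, with $Z$ homogeneous and central modulo $\mathfrak i$. Put $M'=M/\mathfrak iM$, and assume inductively that $M'/ZM'$ is finite-dimensional. By the graded Nakayama lemma, $M'$ is finitely generated over $\mathbb R[Z]$.

The algebra $\mathfrak s$ acts $\mathbb R(Z)$-linearly on $M'\otimes_{\mathbb R[Z]}\mathbb R(Z)$. There $Z$ acts as a nonzero scalar. It also has trace zero, being a sum of commutators. So this space vanishes. Hence $M'$ is a torsion module, and is finite-dimensional. ∎

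## 4. Straight maps

A smooth map $f:G\to H$ is *tame* if $\omega_f$ is slow. It is *straight modulo* an ideal $\mathfrak c$ if there is a homomorphism $\psi:G\to H/e^{\mathfrak c}$ such that $\psi^{-1}f$ is slow in $H/e^{\mathfrak c}$.

If $f$ is tame and straight, then $\log(f^{-1}\psi)\in\mathfrak h/\mathfrak c$ is slow and has slow first derivatives. Lift it linearly to a function $b:G\to\mathfrak h$. The map $fe^b$ is tame and equals $\psi$ modulo $\mathfrak c$. We call this replacement *normalizing* $f$. It does not affect straightness modulo any ideal.

**Proposition 4.1.** *Let $f$ be tame and straight modulo an abelian ideal $\mathfrak c$. Then $\psi$ lifts to a homomorphism $G\to H$. If $f$ is a quasi-isometry followed by a quotient map, some lift is surjective. In particular, if $f$ is a quasi-isometry, then $G\cong H$.*

*Proof.* Normalize $f$. Then $\omega=\omega_f$ takes values in the affine space of linear maps $\mathfrak g\to\mathfrak h$ lifting $\psi$. Since $\mathfrak c$ is abelian, the map
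$$K(\lambda)(X,Y)=[\lambda X,\lambda Y]-\lambda[X,Y]$$
is affine on this space. The Maurer–Cartan equation says that $K(\omega)(X,Y)=Y\omega(X)-X\omega(Y)$.

Let $\pi:S\to G$ send the generators to a basis of $V_1(\mathfrak g)$. For $r_n\to\infty$ and $\int\varphi=1$, put $\lambda_n=\langle\omega\circ\pi\rangle_{1,r_n}$. Integration by parts gives $K(\lambda_n)\to0$. Since $K$ is affine, it has zeros $\lambda_n'$ with $\lambda_n'-\lambda_n\to0$. These are homomorphisms lifting $\psi$.

For surjectivity, choose $r_n$ giving a blow-down at the identity. Let $a$ be the $V_1$-component of $f\pi$. Then $a\circ\delta_{r_n}/r_n$ converges locally uniformly to a Lipschitz function $a_\infty$, which normalization does not change. By (F2), its horizontal derivative is onto $V_1$ almost everywhere.

Concentrate $\varphi$ near a Lebesgue point, so that the vectors $\int(E_ja_\infty)\varphi$ span $V_1$. They are the limits of $\lambda_n'(\pi E_j)$ modulo $\gamma_2$. So $\lambda_n'$ is onto for large $n$. ∎

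To improve straightness we use the following setup. Let $f$ be tame and normalized modulo $\mathfrak c$, where $\mathfrak c=\mathfrak h$ is allowed. Choose a surjective homomorphism $\pi:S\to G$ and put $F=f\pi$. By freeness there is a homomorphism $\theta:S\to H$ lifting $\psi\pi$. The form $\alpha=\omega_F-\theta$ is slow and $\mathfrak c$-valued. Define
$$\xi^g(x)=\log\big(\theta(x)^{-1}F(g)^{-1}F(gx)\big)\in\mathfrak c .$$
Then $\xi=\xi^g$ vanishes at $1$, and the formula for the derivative of $\exp$ gives
$$E\xi+[\theta E,\xi]=J(\operatorname{ad}\xi)\,\alpha(E),\qquad J(z)=\frac z{1-e^{-z}}=1+\frac z2+\cdots. \tag{1}$$
Here $\alpha$ is evaluated at $gx$. Let $\bar\xi^g$ be the class of $\xi^g$ modulo $[\mathfrak h,\mathfrak c]$. It satisfies
$$\bar\xi^g(x)=\bar\xi^1(gx)-\bar\xi^1(g). \tag{2}$$

**Lemma 4.2.** *If $\bar\xi^1\in\mathcal Z^0$, then $f$ is straight modulo $[\mathfrak h,\mathfrak c]$, with a homomorphism lifting $\psi$.*

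*Proof.* By Lemma 3.1(c), $\bar\xi^1-\ell$ is slow for some homomorphism $\ell$. Modulo $[\mathfrak h,\mathfrak c]$, the map $\theta'=\theta e^\ell$ is a homomorphism and $\theta'^{-1}F$ is slow. On $\ker\pi$ the map $F$ is constant, so $\theta'$ is slow there, hence trivial. Thus $\theta'$ descends to $G$. Slowness descends too, because $\pi$ has a polynomial section. ∎

## 5. Groups with an Engel quotient

**Proposition 5.1.** *Suppose that $\mathfrak h/\gamma_4$ has class 3 and has an abelian ideal $\mathfrak k/\gamma_4$ of codimension one. Then every quasi-isometry $f:G\to H$ is straight modulo $\mathfrak k$, with $\psi$ surjective.*

*Proof.* Fix $X_H\notin\mathfrak k$. Split $\mathfrak k/\gamma_4$ into Jordan blocks for $\operatorname{ad}X_H$, and divide by the blocks of size less than 3. This gives a quotient $\mathbb R\ltimes\mathcal W^3$ of both $H$ and $\operatorname{gr}H$, where $\mathcal W$ is a nonzero vector space. In coordinates $(u,y,p,q)$ its left-invariant forms are
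$$du,\qquad dy,\qquad dp-u\,dy,\qquad dq-u\,dp+\tfrac12u^2dy. \tag{3}$$
We use the same letters for the coordinates of maps into these groups.

In $V_1$ we have
$$\ker u=\{Y:[Y,V_2]=0\},\qquad \ker(u,y)=\{Y:[V_1,[V_1,Y]]=0\}.$$
So these subspaces have counterparts in $\operatorname{gr}\mathfrak g$, respected by every graded isomorphism.

Let $\mathfrak k'\subset\mathfrak g$ be the preimage of the first one. Choose a homomorphism $\tau:\mathfrak g\to\mathbb R$ with kernel $\mathfrak k'$, and $X\in\mathfrak g$ with $\tau(X)=1$. Call $Y\in\mathfrak k'$ *admissible* if $[X,[X,Y]]\notin\gamma_4$. Admissible vectors span $\mathfrak k'$ and satisfy $[Y,[X,Y]]\in\gamma_4$. Fix an admissible $Y$.

**Step 1. In every blow-down, $u=h(\tau)$ with $h$ bi-Lipschitz, and $Yy$ is a constant vector of norm at least $c_0=c_0(f,Y)>0$.**

By (F2) and Lemma 2.1(b), $u=h(\tau)$. The same applies to the inverse map, so $h$ is bi-Lipschitz.

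Horizontal lines map to horizontal curves, so $Ep=uEy$ for $E\in V_1$. Thus $\tilde p=p-uy$ satisfies
$$Y\tilde p=0,\qquad X\tilde p=-h'(\tau)y.$$
By (F5), $Y^N(h'(\tau)y)=0$ for large $N$. The factor $h'(\tau)$ is constant on $Y$-lines and nonzero almost everywhere, so $Y^Ny=0$. By Lemma 2.1(a), $Yy$ is constant. The lower bound follows from admissibility and the compactness in (F2).

**Step 2. For every $\varepsilon>0$, the map $f$ satisfies**
$$\rho(T):=\sup_{g\in G,\ |t|\le T}|u(ge^{tY})-u(g)|=O(T^\varepsilon).$$

Let $S$ have two generators $A,B$, and let $z\mapsto(z_A,z_B)$ be its abelianization. Given $g\in G$ and $1\le r\le T$, define $\pi:S\to G$ by $A\mapsto rX$ and $B\mapsto TY$. Let $\hat u,\hat y,\hat p,\hat q$ be the coordinates of $f(g)^{-1}f(g\pi(z))$, divided respectively by $r$, $T$, $rT$, $r^2T$.

The forms (3) have bounded pullbacks under $f$. So wherever $\hat u$ is bounded,
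$$\begin{gathered}A\hat u,\ B\hat y=O(1),\qquad A\hat y,\ A\hat p,\ A\hat q=O(r/T),\\ B\hat p=\hat u\,B\hat y+O(1/r),\qquad B\hat q=\tfrac12\hat u^2B\hat y+O(1/r).\end{gathered}\tag{4}$$

Step 1 and compactness give $\rho(T)=o(T)$. Suppose that $\kappa_*=\limsup\log\rho(T)/\log T$ is positive. If $\kappa_*<1$, choose $0<\kappa<\kappa_*<\kappa'<1$. If $\kappa_*=1$, choose $\kappa=3/4$ and $\kappa'=1$.

Take $T_n$ from Lemma 2.2 and put $r_n=\rho(T_n)$. Choose $g_n$ realizing at least half of the supremum $\rho(T_n)$, and rescale with the data $(g_n,r_n,T_n)$.

By Lemma 2.2 and (F4), the functions $\hat u$ are uniformly equicontinuous on $S$. By (4), all four functions subconverge locally uniformly. Keep the same names for the limits.

By the choice of $g_n$, the limit $\hat u$ is nonconstant on $e^{\mathbb RB}$. By Step 1 at the scales $r_n$, it is nonconstant on $e^{\mathbb RA}$. By Step 1 at the scales $T_n$, we have $\hat y=c\,z_B$ with $c\ne0$. Apply a linear functional on $\mathcal W$ taking $c$ to 1. Since $B\hat y$ converges weak-*, the limit of (4) is
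$$A\hat p=A\hat q=0,\qquad B\hat p=\hat u,\qquad B\hat q=\tfrac12\hat u^2 .$$

By (F5), $A^N\hat u=A^NB\hat p=0$. So $A\hat u=\lambda$ is a nonzero constant, by Lemma 2.1(a). For $Z=[A,B]$ we obtain
$$Z\hat p=\lambda,\qquad Z\hat q=\lambda\hat u.$$
Then $Z^2\hat p=0$, and (F5) gives $Z^N\hat u=0$. By Lemma 2.1, $Z$ kills $\hat u$, and so does the whole ideal $[\mathfrak s,\mathfrak s]$ that it generates.

Hence $[B,W]\hat q=BW\hat q$ for all $W\in[\mathfrak s,\mathfrak s]$. By induction,
$$\big((\operatorname{ad}B)^kZ\big)\hat q=\lambda B^k\hat u .$$
The left side vanishes for large $k$. So $B\hat u=\mu$ is a nonzero constant, and $[B,Z]\hat q=\lambda\mu$.

If $\kappa'<1$, this contradicts the bound $|\hat u(e^{tB})|\le2t^{\kappa'}$ for $t\ge1$.

Otherwise $T_n\le r_n^{4/3}$. Since $[Y,[X,Y]]\in\gamma_4$, (F1) gives
$$|\pi(e^{[B,Z]})|=O\big((r_nT_n^2)^{1/4}\big)=o(r_n).$$
The corresponding $q$-coordinate is therefore $o(r_n^3)$. So $\hat q(e^{[B,Z]})=0$ in the limit, whereas it equals $\lambda\mu\ne0$. This proves Step 2.

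**Step 3. Straightness.**

Put $h(t)=u(e^{tX})$, now for the map $f$ itself. Apply Step 2 to an admissible basis of $\mathfrak k'$. By (F4) for the free group on that basis,
$$|u(gk)-u(g)|\le C_\varepsilon(1+|k|)^\varepsilon\qquad(g\in G,\ k\in e^{\mathfrak k'}). \tag{5}$$
So $u-h(\tau)$ is slow. It remains to show that $h$ is linear up to a slow function.

Rescale with $g=e^{t_0X}$ and $T=r^{s+1}$. Put $\hat h(t)=(h(t_0+rt)-h(t_0))/r$ and $\eta(t)=\hat y(e^{tB})$. On compact subsets of $S$,
$$\hat u-\hat h(z_A)\preceq1/r,\qquad \hat y-\eta(z_B)=O(1/r).$$
The first estimate follows from (5). For the second, write $z=e^{z_BB}z'$. Every bracket in $\log z'$ contains $A$, so
$$|\pi(z')|\le C\max_{l\le s}(rT^{l-1})^{1/l}\le CT/r .$$

Since $(\operatorname{ad}A)^sB=0$, we have $A^sB\in UA$. Thus (4) gives $\int B\hat p\cdot A^s\varphi=O(1/r)$. Also $B\hat p-B(\hat h(z_A)\hat y)\preceq1/r$. Integrating by parts to replace $\hat y$ by $\eta(z_B)$, we get
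$$\int\hat h(z_A)\,\eta'(z_B)\,A^s\varphi\preceq1/r .$$

Choose $\varphi$ whose push-forward to $\mathbb R^2$ is $\varphi_1\otimes\varphi_2$, with $\varphi_1$ arbitrary and $\int\varphi_2=1$. The integral becomes
$$\Big(\int\hat h\,\varphi_1^{(s)}\Big)\Big(\int\eta'\varphi_2\Big).$$
By Step 1 and compactness, the second factor has norm at least $c_0/2$ for large $r$, uniformly in $t_0$. Hence $h^{(s)}\in\mathcal O^{-s}$, and $h\in\mathcal Z^0$ on the group $\mathbb R$. By Lemma 3.1(c), $h(t)-\lambda t$ is slow for some $\lambda$. Step 1 gives $\lambda\ne0$. ∎

**Proof of Theorem 1(c).** In class at most 2 this is Pansu's theorem. Otherwise apply Propositions 5.1 and 4.1 to the given abelian ideal. ∎

## 6. Layers without chains

In this section $f$ is a quasi-isometry, and $\pi$ sends the generators of $S$ to a basis of $V_1(\mathfrak g)$. Suppose the vectors $\ell E_j$ form a basis of $V_1(\mathfrak h)$. If no chain starts in layer $k$, then the system
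$$E_j\xi_{l+1}+[\ell E_j,\xi_l]_{\rm gr}\qquad(l\ge k,\ \xi_l\in V_l) \tag{6}$$
has finite type. Indeed, a vector in the kernel of its symbol has $v_k=0$, and then all $v_l=0$. We give both $\xi_l$ and the $l$-th equation the order $l-k$.

**Proposition 6.1.** *Suppose all bi-Lipschitz self-homeomorphisms of $\operatorname{gr}H$ are affine, and no chain starts in layer 1. Then $f$ is straight modulo $\gamma_2$, with $\psi$ surjective.*

*Proof.* Let $a$ be the $V_1$-component of $F=f\pi$. Put
$$\sigma(r)=\sup_g\ \inf_\ell\ \sup_{\|x\|\le r}|a(gx)-a(g)-\ell(x)|,$$
where $\ell$ ranges over homomorphisms $S\to V_1$. Clearly $\sigma(r)\le Cr$. All blow-downs are graded isomorphisms, so $\sigma(r)=o(r)$ at infinity.

It suffices to prove $\sigma(r)=O(r^\kappa)$ for every $\kappa\in(0,1)$. Then $a\in\mathcal Z^0$, and Lemma 4.2 applies with $\mathfrak c=\mathfrak h$. Blowing down shows that $\psi$ is onto.

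Suppose the bound fails. Lemma 2.2 with $\kappa'=3/2$ gives scales $r_n$. Put $\sigma_n=\sigma(r_n)$, so that $\sigma_n\to\infty$ and $\sigma_n/r_n\to0$. Choose $g_n$ realizing at least half of the supremum, and let $\ell_n$ be a best approximation there. Along a subsequence, $\ell_n\to\ell$, where the $\ell E_j$ form a basis of $V_1$.

Form $\xi^{g_n}$ using the homomorphism $\theta$ with $\theta E_j=\ell_nE_j\in V_1\subset\mathfrak h$. Put
$$\xi_{n,l}(x)=\frac{\xi^{g_n}_l(\delta_{r_n}x)}{\sigma_nr_n^{l-1}}.$$

The function $\xi_{n,1}$ is bounded by 1 on the unit ball. On every ball of radius $t$ it is within $2\max(t^\kappa,t^{3/2})$ of an affine function. The slopes on concentric balls of radii $t$ and $2t$ therefore differ by $O(\max(t^{\kappa-1},t^{1/2}))$. Summing dyadically, the $\xi_{n,1}$ are locally uniformly $\kappa$-Hölder and bounded by $C(1+\|x\|)^{3/2}$.

We claim, by induction on $l$, that on compact sets
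$$E_j\xi_{n,l+1}+[\ell_nE_j,\xi_{n,l}]_{\rm gr}=\tfrac12[\xi_{n,l},\beta_{n,j}]_{\rm gr}+o(1), \tag{7}$$
where $\beta_{n,j}=(\sigma_n/r_n)E_j\xi_{n,1}$ is the first-layer part of $\alpha(E_j)$. Indeed, take layer $l+1$ of (1) and divide by $\sigma_nr_n^{l-1}$. If $\xi_{n,1},\dots,\xi_{n,l}$ are locally bounded, the omitted terms are of three kinds:

- the term without $\xi$ is $O(1/\sigma_n)$;
- terms with one factor $\xi_{l'}$, where $l'<l$, are $O(1/r_n)$;
- terms with at least two factors of $\xi$ are $O(\sigma_n/r_n)$.

Since $\beta_{n,j}$ is bounded, (7) makes $\xi_{n,l+1}$ locally uniformly Lipschitz, and the induction continues.

So the $\xi_{n,l}$ subconverge locally uniformly. The functions $\beta_{n,j}$ tend to zero as distributions, hence weak-*. The limit therefore solves the homogeneous system (6) with $k=1$, and is polynomial by Lemma 3.2(a).

Its first component vanishes at $1$ and has growth at most $3/2$, so it is a homomorphism. But on the unit ball it has distance at least $1/2$ from all homomorphisms. This is a contradiction. ∎

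**Proposition 6.2.** *Let $k\ge2$. Suppose $f$ is straight modulo $\gamma_k$ with $\psi$ surjective, and no chain starts in layer $k$. Then $f$ is straight modulo $\gamma_{k+1}$, with a surjective homomorphism.*

*Proof.* Normalize $f$, so that $\xi=\xi^g$ and $\alpha$ take values in $\gamma_k$. Let $\ell E_j$ be the first-layer part of $\theta E_j$.

We show by induction that $\xi_l\preceq r^{l-k+1}$ on $\|x\|\le r$. For $l=k$ this follows from $E_j\xi_k=\alpha_k(E_j)$ and (F4).

Assume the bound up to layer $l$. A term of (1) in layer $l+1$ with $q\ge1$ factors of $\xi$ and one factor of $\alpha$ is
$$\preceq r^{l+1-k-q(k-1)}\le r^{l-k}.$$
The term $\alpha_{l+1}(E_j)$, and the linear terms in $\xi_{l'}$ with $l'<l$, obey the same bound. Hence
$$E_j\xi_{l+1}+[\ell E_j,\xi_l]_{\rm gr}\preceq r^{l-k}.$$
Integrating with (F4) completes the induction.

The displayed estimate is also the hypothesis of Lemma 3.2(c) for the system (6). With (2), it gives $\bar\xi^1\in\mathcal Z^0$. Apply Lemma 4.2. The new homomorphism is onto because it is onto modulo $\gamma_2$. ∎

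**Proof of Theorem 2.** Combine Propositions 6.1, 6.2 and 4.1. ∎

**Proof of Theorem 1(d).** We may assume $\dim V_1\ge2$. We check the hypotheses of Theorem 2 with $k=1$.

Let $a=(a_k)$ be the first-layer component of a bi-Lipschitz self-homeomorphism of $\operatorname{gr}H$, lifted to $S$. Its horizontal derivative is scalar. So $E_ja_k=0$ for $j\ne k$, and $E_ja_j=E_1a_1$. This system has finite type, since a matrix of rank one is not scalar. Hence $a$ is polynomial and Lipschitz. The Pansu differential is then constant, and the map is affine.

Suppose a chain starts in layer 1. Then $V_1$ acts on the span of the $v_l$ by commuting operators, so the higher layers kill $v_1$. Extend $\chi$ by zero to those layers. The map $X\mapsto\chi(X)v_1$ is a graded derivation of $\operatorname{gr}\mathfrak h\otimes\mathbb C$, because
$$\chi(X)[v_1,X']+\chi(X')[X,v_1]=0 .$$
It has rank one on $V_1$, contrary to the hypothesis. ∎

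## 7. Filiform groups

Let $H$ be filiform of dimension $n\ge4$. For $2\le l\le n-2$, the set
$$K_l=\{Y\in V_1:[Y,V_l]_{\rm gr}=0\}$$
is a line. Say that $H$ has *type I* if these lines coincide, and *type II* otherwise. In type I, let $\mathfrak k$ be the preimage in $\mathfrak h$ of the common line.

Let $\mathfrak c$ be one of the ideals $\gamma_k$ with $k\ge2$, or the ideal $\mathfrak k$ in type I. Put $\mathfrak c^0=\mathfrak c$ and $\mathfrak c^{l+1}=[\mathfrak h,\mathfrak c^l]$. Then
$$\dim\mathfrak c^l/\mathfrak c^{l+1}\le1,\qquad[\mathfrak c,\mathfrak c^l]\subset\mathfrak c^{l+2}. \tag{8}$$

**Proposition 7.1.** *Let $G$ be arbitrary and let $\mathfrak c$ be nonabelian. Let $f:G\to H$ be tame and straight modulo $\mathfrak c$, with $\psi$ surjective. If $\mathfrak c=\mathfrak k$, assume also:*

*(N) For some $Y\in\ker\psi$, the image of $\log f(e^{TY})$ in $\mathfrak h/\mathfrak c^1$ is not $o(T)$.*

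*Then $f$ is straight modulo $\mathfrak c^1$, with a surjective homomorphism.*

*Proof.* Normalize $f$. If $\mathfrak c=\gamma_k$, condition (N) is automatic. Indeed, by Proposition 4.1, modulo $\mathfrak c^1$ we have $f=\psi'e^a$, where $\psi'$ is a surjective homomorphism and $a$ is central with slow derivatives. Choose $Y\in\gamma_k\mathfrak g$ with $\psi'(Y)\neq0$. By (F1), $a(e^{TY})=o(T)$, which gives (N).

**Setup.** The ideals of $\mathfrak h$ inside $\mathfrak c$ are the $\mathfrak c^l$. So $[\mathfrak c,\mathfrak c]=\mathfrak c^m\ne0$ for some $m$. Divide $\mathfrak h$ by $\mathfrak c^{m+1}$.

Let $i$ be maximal with $[\mathfrak c,\mathfrak c^i]\ne0$, and put $d=m-i$. By (8), $i\ge1$ and $d\ge2$. The Jacobi identity gives
$$[\mathfrak c^1,\mathfrak c^i]\subset[\mathfrak h,[\mathfrak c,\mathfrak c^i]]+[\mathfrak c,\mathfrak c^{i+1}]=0. \tag{9}$$
In this proof, subscripts $0,\dots,m$ denote coordinates in a basis adapted to the flag $(\mathfrak c^l)$.

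Let $S$ have generators $E_1,E_2,\dots$ of weight 1, which $\pi$ maps to generators of $\mathfrak g$. Give it one more generator $E_0$, **of weight $d$**, with $\pi E_0=Y$. For $j\ge1$,
$$[\theta E_j,\xi]_l=n_{jl}\,\xi_{l-1}+(\text{a linear combination of }\xi_0,\dots,\xi_{l-2}),$$
where $\xi_{-1}=0$. Since $\psi$ is onto, we can choose $\pi E_1$ with $n_{1l}\ne0$ for $1\le l\le m$.

For $l<m$, equation (1) is linear:
$$E_j\xi_l+[\theta E_j,\xi]_l=\alpha_l(E_j)\quad(j\ge1),\qquad E_0\xi_l=\alpha_l(E_0). \tag{10}$$

**Step 1. For a suitable $\theta$, we have $\xi^g_l\preceq r^{l+1}$ on $\|x\|\le r$, for all $l<m$.**

Write $\zeta=\xi^1$. By (10) and induction on $l$, we have $\zeta_l\in\mathcal Z^{d+l}$ for $l<m$. Consider the system
$$E_j\zeta_l+n_{jl}\zeta_{l-1}\quad(j\ge1,\ 0\le l<m),\qquad E_0\zeta_{m-1}.$$
Give $\zeta_l$ the order $l$. The equations then have orders $l-1$ and $i-1$.

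This system has finite type. If $\chi(E_j)\ne0$ for some $j\ge1$, its symbol forces $v_0,v_1,\dots$ to vanish in turn. Otherwise $\chi(E_0)\ne0$. The $E_1$-equations then kill $v_0,\dots,v_{m-2}$, and the last equation kills $v_{m-1}$.

Suppose $\zeta_l\in\mathcal Z^{\kappa+1+l}$ for all $l<m$, where $\kappa\ge1$. By (10), each equation of order $e$ lies in $\mathcal Z^{\kappa+e}$. Lemma 3.2(b) gives $\zeta_l\in\mathcal Z^{\kappa+l}$. Iterating, we reach $\zeta_l\in\mathcal Z^{l+1}$.

Hence $\alpha_l(E_0)\in\mathcal O^0\cap\mathcal Z^{l+1-d}$. For $l+1<d$, Lemma 3.1(b) provides constants, which we absorb into $\theta E_0$. After this change,
$$\alpha_l(E_0)\in\mathcal O^{l+1-d}\qquad(l<m).$$
The claim now follows from (10) and Lemma 3.1(a), by induction on $l$.

In particular $\xi^1_0(e^{TE_0})=O(T^{1/d+\varepsilon})=o(T)$. So (N) forces $\theta E_0\notin\mathfrak c^1$. By (9),
$$[\theta E_0,\xi]_m=c\,\xi_i+(\text{a linear combination of }\xi_0,\dots,\xi_{i-1}),\qquad c\ne0 .$$

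**Step 2. The equation in the top coordinate.**

For $\xi=\xi^g$, consider the system
$$E_j\xi_l+n_{jl}\xi_{l-1}\quad(j\ge1,\ 1\le l\le m),\qquad E_0\xi_{m-1},\qquad E_0\xi_m+c\,\xi_i. \tag{11}$$
With $\xi_l$ of order $l$, the equations have orders $l-1$, $i-1$ and $i$.

This system also has finite type. Let $v$ lie in the kernel of its symbol at $\chi\ne0$.

- If $\chi(E_1)=0$, then $v_0=\dots=v_{m-1}=0$. It follows that $\chi(E_j)v_m=0$ for all $j\ge0$, so $v=0$.
- If $\chi(E_1)\ne0$ and $v\ne0$, then all $v_l$ are nonzero. The second equation gives $\chi(E_0)=0$, and the third gives $cv_i=0$, which is impossible.

We now check the hypothesis of Lemma 3.2(c). By Step 1, the terms $\alpha_l(E_j)$ and all omitted linear terms in (1) satisfy the required bounds pointwise.

The only nonlinear term is $\frac12[\xi,\alpha(E_j)]_m$. By (9), it is a linear combination of $\xi_i\alpha_0(E_j)$ and of products $\xi_l\alpha_{l'}(E_j)$ with $l<i$.

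For $j\ge1$ it is $\preceq r^{i+1}\le r^{m-1}$, as required. For $j=0$, the products with $l<i$ are $\preceq r^i$. By (10), the remaining one is
$$\xi_i\,\alpha_0(E_0)=E_0(\xi_i\xi_0)-\xi_0\,\alpha_i(E_0).$$
Its average at scale $r$ is $\preceq r^{i+2-d}+r\le2r^i$.

So Lemma 3.2(c) applies to (11). With (2), it gives $\xi^1_0\in\mathcal Z^0$. By Lemma 4.2, $f$ is straight modulo $\mathfrak c^1$. The new homomorphism is nonzero on $Y$ by (N), so it is onto. ∎

**Proof of Theorem 1(b).** Dimensions at most 3 follow from (c). Let $n\ge4$ and let $f:G\to H$ be a quasi-isometry.

In type I, Proposition 5.1 shows that $f$ is straight modulo $\mathfrak k$. Step 1 of its proof gives (N) for any admissible $Y$.

In type II we use Proposition 6.1. A chain starting in layer 1 would have $v_1,\dots,v_{n-1}$ all nonzero. Then $\ker\chi=K_l\otimes\mathbb C$ for every $l$, which is impossible.

Next let $X,Y$ span two distinct lines $K_l$. Take coordinates $(u,y,p)$ on the Heisenberg quotient as in (3), with $u,y$ dual to $X,Y$. Graded automorphisms preserve each $K_l$. So every bi-Lipschitz self-homeomorphism of $\operatorname{gr}H$ satisfies $Yu=Xy=0$. The argument of Step 1 in §5 uses only $(u,y,p)$, and shows that $Yy$ is constant. By symmetry $Xu$ is constant, so the map is affine. Thus $f$ is straight modulo $\gamma_2$.

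In either type, apply Proposition 7.1 repeatedly until the ideal is abelian. Then apply Proposition 4.1. ∎

## 8. Dimension at most six

Abelian direct factors cancel, so after multiplying by one we may assume $\dim H=6$. We use de Graaf's list of the 34 real nilpotent Lie algebras of dimension 6 [dG]; see also [Co]. The following six sets are the only ones whose members share a Carnot algebra. The Carnot member is listed first.

1. $L_{6,16},\ L_{6,14}$.
2. $L_{6,18},\ L_{6,15},\ L_{6,17}$.
3. $L_{6,25},\ L_{6,23}$.
4. $L_{6,3},\ L_{6,5},\ L_{6,10}$.
5. $L_{6,9},\ L_{6,24}(0),\ L_{6,24}(1),\ L_{6,24}(-1)$.
6. $L_{6,7},\ L_{6,6},\ L_{6,11},\ L_{6,12},\ L_{6,13}$.

By Pansu's theorem it suffices to separate the members of each set. Sets 1 and 2 are filiform. The algebras $L_{6,25}$, $L_{6,3}$ and $L_{6,7}$ are covered by Theorem 1(c). This settles sets 1–3.

For sets 4 and 5 we use the cubic form $\Omega\mapsto\Omega^3$ from $H^2$ to $H^6$. It is a quasi-isometry invariant by [GK, Corollary C]. Write $ij\to k$ for $[x_i,x_j]=x_k$, and let $e_{ij}$ be the dual basis of 2-forms.

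**Set 4.** The algebra $L_{6,5}$ has brackets $12\to3$, $13\to5$, $24\to5$. The form $e_{15}+e_{34}+e_{26}$ is closed and has nonzero cube.

The algebra $L_{6,10}$ has brackets $12\to3$, $13\to6$, $45\to6$. Each basis vector commutes with both $x_1,x_3$ or with both $x_4,x_5$. The cocycle identity then puts $x_6$ in the kernel of every closed 2-form, so all cubes vanish.

**Set 5.** These algebras have brackets $12\to3$, $13\to5$, $23\to6$, together with
$$[x_2,x_4]=\eta x_5,\qquad[x_1,x_4]=\epsilon x_6 .$$
Here $(\eta,\epsilon)$ is $(0,0)$, $(1,0)$, $(1,1)$ or $(1,-1)$. A 2-form $\Omega$ is closed exactly when
$$\Omega_{35}=\Omega_{36}=\Omega_{45}=\Omega_{46}=\Omega_{56}=0,\qquad\Omega_{16}=\Omega_{25},\qquad\Omega_{34}=\eta\Omega_{15}-\epsilon\Omega_{26}.$$
With $(a,b,c)=(\Omega_{15},\Omega_{16},\Omega_{26})$, the cubic form is a nonzero multiple of $(ac-b^2)(\eta a-\epsilon c)$.

In the first case it vanishes. In the other three it defines a real conic together with a line that is respectively tangent to, secant to, or disjoint from the conic. So the four forms are inequivalent.

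**Set 6.** Let $f:G\to H$ be a quasi-isometry.

*The case $\mathfrak h=L_{6,6}=L_{5,6}\oplus\mathbb R$.* By Proposition 5.1, $f$ is straight modulo $\mathfrak k$. Its projection to the type I filiform factor $L_{5,6}$ satisfies (N), by Step 1 in §5. Proposition 7.1, applied to this projection, shows that $f$ is straight modulo the abelian ideal $\gamma_2\oplus\mathbb R$. Hence $G\cong H$.

The remaining algebras have the following brackets:

- $L_{6,12}$: $12\to3$, $13\to4$, $14\to6$, $25\to6$.
- $L_{6,11}$: the same, and also $23\to6$.
- $L_{6,13}$: $12\to3$, $13\to5$, $24\to5$, $15\to6$, $34\to6$.

*The case $\mathfrak g=L_{6,13}$ and $\mathfrak h=L_{6,11}$ or $L_{6,12}$.* Proposition 5.1 applies to $f$. Proposition 4.1, applied to $G\to H/\gamma_4$, then gives $\mathfrak g/\gamma_4\cong\mathfrak h/\gamma_4$. But the centralizer of the derived algebra is abelian in $\mathfrak h/\gamma_4$ and nonabelian in $\mathfrak g/\gamma_4$.

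*The case $\mathfrak g=L_{6,12}$ and $\mathfrak h=L_{6,11}$.* Apply Proposition 5.1 with $X_H=x_1$, $X=x_1$ and $Y=x_2$. Normalize $f$ by a factor $e^{bx_1}$. This leaves the coordinate $y$ unchanged, and gives
$$\omega_f(x_1)\in\lambda x_1+\mathfrak k,\qquad\omega_f(x_2)\in\mathfrak k,\qquad\lambda\ne0 .$$

The weights $(1,2,3,4,3,5)$ define dilations $\Delta_t$ of $H$. Define $\pi_n:S\to G$ by $A\mapsto nx_1$ and $B\mapsto n^2x_2$. Put $F_n=\Delta_{1/n}(f(1)^{-1}f\pi_n)$. By tameness, on compact sets
$$\omega_{F_n}(A)=\lambda x_1+o(1),\qquad\omega_{F_n}(B)=(B\hat y)\,x_2+o(1).$$
Here $B\hat y$ is bounded. By Step 1 in §5, it subconverges weak-* to a constant $c\ne0$. So $F_n$ subconverges to the homomorphism with $A\mapsto\lambda x_1$ and $B\mapsto cx_2$.

Every $\pi_n$ kills $[B,[A,B]]$, because $[x_2,x_3]=0$ in $L_{6,12}$. The limit must kill it too. But the limit sends it to $\lambda c^2x_6\ne0$.

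This contradiction completes the proof of Theorem 1(a). ∎
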